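\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bn}{\mathbf n}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[The complexity of the expansions of $\pi$ and $1/\pi$]
{Repetitions in the expansions of $\pi$ and $1/\pi$, and a lower bound
of order $n\log n$ for the complexity of $1/\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

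\begin{abstract}
Let $p(n,\xi,b)$ be the number of distinct blocks of $n$ digits in the
$b$-ary expansion of $\xi$. We prove that the sum of $1/p(n,1/\pi,b)$ over
$n\le N$ is $O(\log\log N)$, uniformly in the base. Hence $p(n,1/\pi,b)$
exceeds a positive constant times $n\log n$ infinitely often. For $\pi$
itself, we obtain the lower bound $n(\log n)^{1/2-\eps}$ outside a set of
logarithmic density zero. Both results come from a mean value theorem for the
first minimum of a family of lattices of rank three. Its proof uses
approximations of all sizes at once and does not require their heights to be
far apart.
\end{abstract}

\subjclass[2020]{11A63 (primary); 11J82, 11J87, 68R15 (secondary)}
\keywords{Complexity, $b$-ary expansion, repetition, interpolation determinant}

\maketitle

\section{Introduction}

Let $b\ge2$ be an integer and write an irrational real number $\xi$ as
$$
\xi=\lfloor\xi\rfloor+\sum_{k\ge1}\frac{a_k}{b^k},\qquad a_k\in\{0,1,\ldots,b-1\}.
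$$
The complexity of $\xi$ in base $b$ is the function
$$
p(n,\xi,b)=\#\{a_{k+1}\ldots a_{k+n}:k\ge0\},\quad n\ge1 .
$$
It is nondecreasing, and it is at least $n+1$ by the theorem of Morse and
Hedlund \cite{MoHe}. One expects $p(n,\xi,b)=b^n$ when $\xi$ is $\sqrt2$,
$\mathrm e$, $\log 2$, $\pi$ or $1/\pi$, but the known lower bounds are barely
larger than $n$.

For algebraic irrational $\xi$, Adamczewski and Bugeaud \cite{AdBu07} deduced
from the Subspace Theorem that $p(n,\xi,b)/n$ tends to infinity. Bugeaud and
Evertse \cite{BuEv08} showed that $p(n,\xi,b)>n(\log n)^\eta$ infinitely often
if $\eta<1/11$, and Stephan \cite{St26} has recently extended this to
$\eta<1/2$.

For the classical transcendental constants, the main source of information has
been the irrationality exponent. Adamczewski \cite{Ad10} observed that
$p(n,\xi,b)-n$ tends to infinity when this exponent is $2$. Bugeaud and Kim
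\cite{BuKi17,BuKi19} studied how early a block can be repeated, and reached the
same conclusion for every exponent below $2.5099\ldots$ When the exponent is
$2$, Bugeaud, Kaneko and Kim \cite{BKK} proved that
$\limsup p(n,\xi,b)/n\ge4/3$. This applies to $\pi$ and $1/\pi$, by the
recent theorem of OpenAI \cite{OAI} that $\pi$ has irrationality exponent $2$.
Yu \cite{Yu1,Yu2} then established Ridout's theorem for $\pi$ and derived from
it that $\limsup p(n,\pi,b)/n\ge2$. The irrationality exponent alone cannot
give more than a linear bound, since $\sum 2^{-2^k}$ has exponent $2$ and linear
complexity.

The purpose of this paper is to show that there is an absolute constant $c>0$
such that, in every base $b$, each of the inequalities
\begin{equation}\label{eq:intro}
p(n,1/\pi,b)\ge c\,n\log n,\qquad
p(n,\pi,b)\ge c\,n\Bigl(\frac{\log n}{\log\log n}\Bigr)^{1/2}
\end{equation}
holds for infinitely many $n$. The first one is stronger than the bounds for
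algebraic numbers recalled above.

Our results on digits are stated in Section~\ref{sec:results}, and the
Diophantine theorem behind them in Section~\ref{sec:mean}. We deduce the former
from the latter in Sections~\ref{sec:comb} and~\ref{sec:deduce}. The
Diophantine theorem is proved in Sections~\ref{sec:interp}
to~\ref{sec:estimates}. Section~\ref{sec:remarks} records what the method leaves
open.

Throughout, $\N=\{0,1,2,\ldots\}$, $x^+=\max\{x,0\}$, and $\|x\|$ is the distance
from $x$ to the nearest integer. The constants implied by $O$, $\ll$ and $\gg$
are absolute, and $N$ is a real number exceeding a suitable absolute constant.

\section{Complexity of the expansions of $\pi$ and $1/\pi$}\label{sec:results}

Our main result bounds the complexity of $1/\pi$ from below on average.

\begin{theorem}\label{thm:inv}
For every integer $b\ge2$, we have
$$
\sum_{n\le N}\frac1{p(n,1/\pi,b)}\ll\log\log N .
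$$
\end{theorem}

Since the sign of $\sin 2^k$ is $(-1)^{\lfloor2^k/\pi\rfloor}$, the case $b=2$ is
also a statement on the sequence of signs of $\sin2,\sin4,\sin8,\ldots$ For $\pi$
we obtain a weaker estimate.

\begin{theorem}\label{thm:pi}
For every integer $b\ge2$ and every real number $w\ge1$, we have
$$
\sum_{\substack{n\le N\\ p(n,\pi,b)\le wn}}\frac1n\ll w^2\log\log N .
$$
\end{theorem}

\begin{corollary}\label{cor}
Let $b\ge2$ be an integer.

(i) Each inequality in \eqref{eq:intro} holds for infinitely many $n$.

(ii) For every $\eps>0$, we have
$$
p(n,1/\pi,b)\ge n(\log n)^{1-\eps}\quad\text{and}\quad
p(n,\pi,b)\ge n(\log n)^{1/2-\eps}
$$
for all $n$ outside a set of logarithmic density zero.
\end{corollary}

\begin{proof}
The first inequality in \eqref{eq:intro} follows from Theorem~\ref{thm:inv},
because $\sum_{2\le n\le N}1/(n\log n)\sim\log\log N$. For the second, take $w$ to
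be a small constant times $(\log N/\log\log N)^{1/2}$ in Theorem~\ref{thm:pi}. Then
some $n$ in $[\sqrt N,N]$ satisfies $p(n,\pi,b)>wn$. In (ii) we may assume
$\eps<1/2$. The two theorems show that the sum of $1/n$ over the exceptional
$n\le N$ is $O((\log N)^{1-\eps}\log\log N)$.
\end{proof}

In particular, neither number has an automatic expansion in any base, as
automatic sequences have linear complexity \cite{Co72}.

Following \cite{BuKi19}, let $r(n,\xi,b)$ be the length of the shortest prefix of
$a_1a_2\ldots$ in which some block of length $n$ occurs twice. We have
$r(n,\xi,b)\le p(n,\xi,b)+n$, but $r$ may be linear while $p$ is exponential.
Thus the next result is not contained in Theorem~\ref{thm:inv}.

\begin{theorem}\label{thm:r}
For every integer $b\ge2$, there are infinitely many $n$ such that
$$
r(n,1/\pi,b)\gg\frac{n(\log n)^{1/2}}{\log\log n}.
$$
\end{theorem}

\section{A mean value theorem for rational approximation to $\pi$}\label{sec:mean}

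Let $b\ge2$ be an integer, let $\xi$ be $1/\pi$ or $\pi$, and let
$\lambda,\rho,n$ be real numbers with
\begin{equation}\label{eq:range}
0<\lambda\le1/10,\qquad4\lambda\le\rho\le1-4\lambda,\qquad\lambda n\ge40 .
\end{equation}
We define a lattice $\Gamma(n)$ of integer triples $(P,Q,R)$, and three
exponents, by the following table.
$$
\begin{array}{c|c|ccc}
\xi&\Gamma(n)&e_1&e_2&e_0\\ \hline
1/\pi&b^{\lceil n\rceil}\mid Q+R,\quad b^{\lceil\rho n\rceil}\mid R
&1+\lambda&\rho+\lambda&-2\lambda\\
\pi&b^{\lceil n\rceil}\mid P,\quad b^{\lceil\rho n\rceil}\mid Q+R
&1+2\lambda&\rho-\lambda&-\lambda
\end{array}
$$
In both cases $e_1>e_2>e_0$ and $e_0+e_1+e_2=1+\rho$.

\begin{definition}
We denote by $\kappa(n)=\kappa_{\xi,b,\lambda,\rho}(n)$ the largest real number
$\kappa$ for which the system
\begin{equation}\label{eq:system}
|P|\le b^{(e_1-\kappa)n},\qquad|R|\le b^{(e_2-\kappa)n},\qquad
|Q-\pi P|\le b^{(e_0-\kappa)n}
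\end{equation}
has a non-zero solution in $\Gamma(n)$.
\end{definition}

The lattice $\Gamma(n)$ has index $b^{\lceil n\rceil+\lceil\rho n\rceil}$ in $\Z^3$,
so Minkowski's theorem gives $\kappa(n)\ge-1/n$. The next theorem says that, on
average, very little can be gained over this trivial bound.

\begin{theorem}\label{thm:mean}
If $1/\log N\le\lambda\le1/10$ and $4\lambda\le\rho\le1-4\lambda$, then
$$
\int_{(\log N)^9}^N\kappa(n)^+\,\frac{dn}n\ll
\begin{cases}
\lambda\log\log N,&\text{if }\xi=1/\pi,\\
\log\log N,&\text{if }\xi=\pi.
\end{cases}
$$
\end{theorem}

The proof compares two estimates for an interpolation determinant in the sense
of Laurent \cite{La91}. We take from \cite{OAI} the use of weighted simplices,
of the periods $2\pi\ii j$ and of truncated logarithms, as well as an
interpolation theorem, quoted as Theorem~\ref{thm:OAI} below. The idea of
extracting a power of $b$ from such a determinant by counting indices of low
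weight is taken from \cite{Yu1,Yu2}.

There are three further ingredients. First, we interpolate on a two-dimensional
progression and count indices at two successive stages, which allows us to
treat triples instead of fractions. Second, the triples we want to study have
heights very close to each other, so Theorem~\ref{thm:OAI} does not apply to
them. We handle them by an explicit change of variables, and we apply that
theorem only to auxiliary triples supplied by Minkowski's theorem. Third, we
expand in Fourier series along the imaginary axis. This makes the analytic
estimate asymptotically sharp, and is the source of the factor $\lambda$ when
$\xi=1/\pi$.

\section{Auxiliary combinatorial lemmas}\label{sec:comb}

The factor of length $g$ at position $s\ge0$ of a word $a_1a_2\ldots$ is
$a_{s+1}\ldots a_{s+g}$. A pair of integers $0\le s<t$ is a \emph{repetition of
length $g$} if the factors of length $g$ at $s$ and at $t$ coincide. For the word
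of digits of $\xi$, the fractional parts of $b^s\xi$ and $b^t\xi$ then differ by at
most $b^{-g}$. We put
$$
s^*=s\quad\text{if }\xi=1/\pi,\qquad s^*=t-s\quad\text{if }\xi=\pi .
$$

\begin{lemma}\label{lem:surplus}
Assume \eqref{eq:range}. If the expansion of $\xi$ has a repetition $(s,t)$ of
length at least $3\lambda n$ with
$$
n\le t\le n+\lambda n/4,\qquad\rho n\le s^*\le\rho n+\lambda n/4,
$$
then $\kappa(n)\ge\lambda/5$.
\end{lemma}

\begin{proof}
For $\xi=1/\pi$ we take, as in \cite{AdBu07},
$$
P=\lfloor b^t/\pi\rfloor-\lfloor b^s/\pi\rfloor,\qquad Q=b^t-b^s,\qquad R=b^s .
$$
This triple lies in $\Gamma(n)$, with $|P|\le b^t$ and
$|Q-\pi P|\le\pi b^{-3\lambda n}$. Hence \eqref{eq:system} holds with
$\kappa=\lambda/5$.

For $\xi=\pi$, put $X=b^{3\lambda n/2}$. By Dirichlet's theorem there is an integer
$q$ with $1\le q\le X$ and $\|qb^t\pi\|\le1/X$. The repetition gives
$\|qb^s\pi\|\le2/X$. Let $Q$ and $Q'$ be the integers nearest to $qb^t\pi$ and
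$qb^s\pi$, and set $P=qb^t$ and $R=b^{t-s}Q'-Q$. Then $(P,Q,R)$ lies in $\Gamma(n)$
and
$$
|P|\le b^{(1+7\lambda/4)n},\qquad|R|\le3b^{(\rho-5\lambda/4)n},\qquad
|Q-\pi P|\le b^{-3\lambda n/2}.
$$
Since $\lambda n\ge40$, we again get \eqref{eq:system} with $\kappa=\lambda/5$.
\end{proof}

A word of low complexity has many repetitions, and they cannot all be
concentrated in a few places.

\begin{lemma}\label{lem:pairs}
Consider an infinite word which is not eventually periodic, and let $p$ be its
complexity function. Let $\ell,L$ be positive integers and put $g=64\ell$. Say
that two integers $a,a'$ in $[L,2L)$ are linked if a common factor of length
$63\ell$ occurs at a position in $[a\ell,(a+2)\ell)$ and at a position in
$[a'\ell,(a'+2)\ell)$. Then there are at least $L^2\ell/(2p(g))$ ordered linked
pairs.
\end{lemma}

\begin{proof}
Call $a$ regular if the $\ell$ factors of length $g$ at the positions in
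$[a\ell,(a+1)\ell)$ are distinct. Let $L_1$ be the number of regular indices. By
the Cauchy--Schwarz inequality, at least $(L_1\ell)^2/p(g)$ ordered pairs of the
corresponding positions carry equal factors. Each pair of regular indices
accounts for at most $\ell$ of them. This gives at least $L_1^2\ell/p(g)$ linked
pairs.

If $a$ is not regular, then a factor of length $g$ at some position in
$[a\ell,(a+1)\ell)$ has a period less than $\ell$. Attach to $a$ the two-sided
periodic extension of this factor, taken up to shift. Two indices with the same
extension are linked.

Each of these periodic stretches ends, since the word is not eventually
periodic. For $g/2<i\le g$, consider the factor of length $g$ whose $i$-th letter
is the first one to break the period. By the theorem of Fine and Wilf
\cite{FW}, its first $g/2$ letters determine the extension, and the whole
factor then determines $i$. Thus there are at most $2p(g)/g\le p(g)/\ell$
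extensions. By the Cauchy--Schwarz inequality, the indices which are not regular
give at least $(L-L_1)^2\ell/p(g)$ linked pairs. We conclude by adding the two
counts.
\end{proof}

\section{Proofs of Theorems~\ref{thm:inv}, \ref{thm:pi} and~\ref{thm:r}}
\label{sec:deduce}

In this section we assume Theorem~\ref{thm:mean}. Let
$1/\log N\le\lambda\le1/10$. Let $\cE$ be the set of pairs $(n,\rho)$ such that
$$
(2\log N)^9\le n\le N^2,\qquad4\lambda\le\rho\le1-4\lambda,\qquad
\kappa_{\xi,b,\lambda,\rho}(n)\ge\lambda/5 .
$$
We write $|\cdot|$ for the measure $d\rho\,dn/n$. Applying Theorem~\ref{thm:mean}
with $N^2$ in place of $N$ and integrating over $\rho$, we get
\begin{equation}\label{eq:E}
|\cE|\ll\log\log N\quad(\xi=1/\pi),\qquad
|\cE|\ll\lambda^{-1}\log\log N\quad(\xi=\pi).
\end{equation}

\begin{lemma}\label{lem:area}
There is an absolute constant $C\ge3$ such that
$$
\sum_g\Bigl(\frac g{p(g,\xi,b)}-C\lambda\Bigr)^+\ll|\cE|+\log\log N,
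$$
where $g$ runs over the powers of $2$ up to $N$.
\end{lemma}

\begin{proof}
Each term is at most $1$, so we may assume that $g\ge(\log N)^{10}$. Apply
Lemma~\ref{lem:pairs} with $\ell=g/64$ and $L=\lceil8/\lambda\rceil$. There are at
least $L^2\ell/(4p(g,\xi,b))-80L$ linked pairs with $a'\ge a+80$. Each of them
gives a repetition $(s,t)$ of length $63\ell$ with $s\ge80\ell$ and
$t-s\ge78\ell$. Consider the set of $(n,\rho)$ defined by
\begin{equation}\label{eq:square}
t-\ell\le n\le t,\qquad s^*-\ell\le\rho n\le s^* .
\end{equation}
On this set we have $4\ell\le\lambda n\le17\ell$, and both $\rho n$ and $n-\rho n$
are at least $77\ell\ge4\lambda n$. By Lemma~\ref{lem:surplus}, the set is
contained in $\cE$. In the coordinates $n$ and $y=\rho n$, it is a square of side
$\ell$ and the measure is $dn\,dy/n^2$. So it has measure at least
$(\lambda/17)^2$.

For a given $g$, a point satisfies \eqref{eq:square} for $O(1)$ pairs $(a,a')$.
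Hence the part of $\cE$ on which $4\ell\le\lambda n\le17\ell$ has measure
$\gg(g/p(g,\xi,b)-C\lambda)^+$. Every $n$ lies in at most three of these ranges as
$g$ varies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inv}]
Take $\lambda=1/\log N$. By Lemma~\ref{lem:area} and \eqref{eq:E}, the sum of
$g/p(g,1/\pi,b)$ over the powers of $2$ up to $N$ is $O(\log\log N)$. The sum of
$1/p(n,1/\pi,b)$ over $g\le n<2g$ is at most $g/p(g,1/\pi,b)$, and the theorem
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pi}]
Take $\lambda=1/(4Cw)$. We may assume that $\lambda\ge1/\log N$, since the theorem
is trivial otherwise. If $g\le n<2g$ and $p(n,\pi,b)\le wn$, then
$g/p(g,\pi,b)-C\lambda\ge1/(4w)$. By Lemma~\ref{lem:area} and \eqref{eq:E}, this
happens for $O(w^2\log\log N)$ powers $g$ of $2$. Each contributes at most $1$ to
the sum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:r}]
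Let $w$ be an integer with $2\le w\le(\log N)/50$, and suppose that
$r(g,1/\pi,b)\le wg$ for every integer $g$ in $[\sqrt N,N]$. Take
$\lambda=1/(50w)$.

For such a $g$ there is a repetition $(s,t)$ of length $g$ with $t\le(w-1)g$. If
$t-s<g/4$, we replace $t-s$ by one of its multiples in $[g/4,g/2)$. In all cases
we obtain a repetition of length at least $g/2$ with $t-s\ge g/4$ and
$t\le(w-1/2)g$. For each integer $u$ in $[g/8,g/4]$, the pair $(s+u,t+u)$ is a
repetition of length at least $g/4$. Let
$$
t+u-1<n\le t+u,\qquad s+u-\lambda n/4\le\rho n\le s+u .
$$
Since $\lambda n\le g/50$, the hypotheses of Lemma~\ref{lem:surplus} hold and
$(n,\rho)$ lies in $\cE$. So the part of $\cE$ on which $g/4\le n\le wg$ has measure
$\gg\lambda/w\gg w^{-2}$.

Letting $g$ run over the powers of $8w$, we get
$|\cE|\gg(\log N)/(w^2\log\log N)$. Now \eqref{eq:E} gives
$w\gg(\log N)^{1/2}/\log\log N$. As $N$ is arbitrarily large, this proves the
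theorem.
\end{proof}

\section{Auxiliary results on interpolation}\label{sec:interp}

When positive weights are assigned to the variables, the \emph{degree} of a
polynomial means its weighted degree. The \emph{jet of order $y$} of a power
series consists of its terms of weight less than $y$.

The following statement is obtained from \cite[Theorem~2.1]{OAI} by taking
$w_0=v_0=1$ and restricting to the hyperplane $Y=1$. That theorem is also
reproduced in \cite[Theorem~2.1]{Yu1}.

\begin{theorem}[OpenAI]\label{thm:OAI}
Let $d,K$ be positive integers and let $\theta$ be a rational number with
$0<\theta<1$ and $K\theta^d<1$. Let $\omega_1,\ldots,\omega_d$ be positive rational
numbers, each exceeding a threshold which depends only on $d,K,\theta$ and on the
preceding ones. Give $X_i$ the weight $\omega_i$, and give the $i$-th local
coordinate at a point of $\C^d$ the weight $\omega_i/\theta$. Consider $K$ points
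of $\C^d$ whose $i$-th coordinates are pairwise distinct for each $i$. Then, for
every sufficiently large and sufficiently divisible integer $y$, the
polynomials in $X_1,\ldots,X_d$ of degree at most $y$ take arbitrary jets of order
$y$ at these points.
\end{theorem}

The lower bound for $y$ may depend on the points. We need a little uniformity.

\begin{lemma}\label{lem:uniform}
Keep this notation, and let $J,D_0$ be positive integers. There is a finite set
$\mathcal D$ of integers $D\ge D_0$ with the following property. For every
configuration of points as above, there is $D$ in $\mathcal D$ such that the
conclusion of Theorem~\ref{thm:OAI} holds for $y=D,2D,\ldots,JD$.
\end{lemma}

\begin{proof}
The configurations form a quasi-affine variety. Those for which a given $D$
fails form a closed subset. The intersection of these subsets over all $D\ge D_0$
is empty, so some finite intersection is empty.
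\end{proof}

For points on a line, and weights in a suitable relation, no separation of the
weights is needed.

\begin{lemma}\label{lem:chain}
Let $0<n_1<\cdots<n_{k+1}$ be real numbers and let $K\le n_{k+1}/n_1$ be a positive
integer. Give $X_i$ the weight $n_i$ and the $i$-th local coordinate $U_i$ the
weight $n_{i+1}$. Let $c_1,\ldots,c_k$ be non-zero complex numbers. Then, for every
real $y$, the polynomials in $X_1,\ldots,X_k$ of degree at most $y+Kn_1$ take
arbitrary jets of order $y$ at the points $(jc_1,\ldots,jc_k)$, $0\le j<K$.
\end{lemma}

\begin{proof}
We may assume that all the $c_i$ equal $1$. For $i<k$, the polynomial
$D_i=X_{i+1}-X_i$ has degree $n_{i+1}$. At each of our points,
$$
D_i=U_{i+1}-U_i,\qquad U_i=U_k-D_i-\cdots-D_{k-1}.
$$
Hence the local coordinates $D_1,\ldots,D_{k-1},U_k$, with weights
$n_2,\ldots,n_{k+1}$, define the same jets as $U_1,\ldots,U_k$. Let $w(\gamma)$ be the
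weight of the monomial $D^\gamma$. The space of jets is
$$
\bigoplus_{w(\gamma)<y}D^\gamma\cdot\C[X_k]\Big/\prod_{j<K}(X_k-j)^{a_\gamma},
\qquad a_\gamma=\Bigl\lceil\frac{y-w(\gamma)}{n_{k+1}}\Bigr\rceil .
$$
Now $D^\gamma X_1^a$ equals $D^\gamma X_k^a$ plus terms of higher total degree in the
$D_i$. So the polynomials $D^\gamma X_1^a$ with $a<Ka_\gamma$ span this space. Their
degree is at most $w(\gamma)+Ka_\gamma n_1\le y+Kn_1$.
\end{proof}

The next lemma is a multiplicity estimate of Shidlovskii's type; compare
\cite{BeBe85}.

\begin{lemma}\label{lem:shid}
Let $\partial$ be a nilpotent endomorphism of a complex vector space $E$ of finite
dimension $d$. Let $E=E_0\supset E_1\supset\cdots$ be $\partial$-stable subspaces,
eventually zero, and let $G_0\subset G_1\subset\cdots$ be subspaces, eventually equal
to $E$. Put $\nabla=Y\,d/dY+\partial$. Then there is a $\partial$-stable subspace $W$
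of $E$ such that the space of polynomials $F=\sum_hF_hY^h$ with
$$
F_h\in E_h\quad(h\ge0),\qquad(\nabla^\tau F)(1)\in G_\tau\quad(\tau\ge0)
$$
has dimension at most
$$
d^2+\sum_{h\ge0}\dim(W\cap E_h)-\sum_{\tau\ge0}\dim W/(W\cap G_\tau).
$$
\end{lemma}

\begin{proof}
Define a vector bundle $\cF$ on $\mathbb P^1$, with generic fibre $E\otimes\C(Y)$, by
its stalks. At a finite point we require $F$ to be regular. At $1$ we require in
addition that $(\nabla^\tau F)(1)\in G_\tau$ for all $\tau$. At infinity we require
that the coefficient of $Y^h$ in the Laurent expansion lie in $E_h$ for all
$h\ge0$. These conditions define modules over the local rings, by Leibniz' rule
and the monotonicity of the two filtrations. Our space is $H^0(\cF)$.

The operator $\nabla$ preserves every stalk except the one at $1$, which is
preserved by $(Y-1)\nabla$. So $\nabla$ maps $\cF$ to $\cF(1)$. Write
$\cF=\bigoplus_{i=1}^d\mathcal O(a_i)$, choose an integer $a$ in $[0,d]$ different from
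all the $a_i$, and put $\cG=\bigoplus_{a_i>a}\mathcal O(a_i)$. The map
$\cG\to(\cF/\cG)(1)$ induced by $\nabla$ is $\mathcal O$-linear. It vanishes, because the
summands of its target have degree at most $a$. Thus $\cG$ is stable under
$\nabla$. Moreover $h^1(\cG)=0$ and $h^0(\cF)\le d^2+\chi(\cG)$.

If $\cG=0$ we take $W=0$. Otherwise, let $\sum_h\varpi_hY^h$ be a Pl\"ucker vector of
the generic fibre of $\cG$, with coprime polynomial coordinates. It is
multiplied under $\nabla$ by a rational function $f$. By coprimality $f$ is a
polynomial, and by degrees it is a constant. Then $(h-f+\partial)\varpi_h=0$ for all
$h$. As $\partial$ acts nilpotently, only one $\varpi_h$ is non-zero. So the generic
fibre is $W\otimes\C(Y)$ for a $\partial$-stable subspace $W$ of $E$.

The condition at infinity alone defines a bundle with this generic fibre and
with Euler characteristic $\sum_h\dim(W\cap E_h)$. The vectors $(\nabla^\tau F)(1)$
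are related to the Taylor coefficients of $F$ at $1$ by an invertible triangular
transformation. Hence the conditions at $1$ lower the Euler characteristic by
$\sum_\tau\dim W/(W\cap G_\tau)$.
\end{proof}

We end with some lattice point counts.

\begin{lemma}\label{lem:count}
Let $u=(u_0,\ldots,u_m)$ have positive entries with sum $\sigma$, let $H>0$, and put
$V(y)=y^{m+1}/((m+1)!\,u_0\cdots u_m)$. Let $S(y)$ be the set of $x$ in $\N^{m+1}$ with
$u\cdot x<y$, or the set with $u\cdot x\le y$.

(i) For $y>0$ we have $V(y)\le\#S(y)\le V(y+\sigma)$.

(ii) If $\sigma\le\eps H/m$ with $\eps\le1$, and if $c_0,\ldots,c_m$ are $O(1)$, then
$$
\sum_{x\in S(H)}\sum_ic_iu_ix_i=HV(H)\Bigl(\frac{\sum_ic_i}{m+2}+O(\eps)\Bigr).
$$

(iii) Let $x^{(1)},\ldots,x^{(M)}$ be points of $\N^{m+1}$, none occurring more than
$c$ times, and define $y$ by $cV(y)=M$. Then
$$
\frac1M\sum_{a=1}^M\min\{u\cdot x^{(a)},y\}\ge
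\frac H{m+2}\Bigl(m+1+\log\frac M{cV(H)}\Bigr)-\sigma .
$$
\end{lemma}

\begin{proof}
The union of the cubes $x+[0,1)^{m+1}$, for $x$ in $S(y)$, lies between the real
simplices $u\cdot x<y$ and $u\cdot x<y+\sigma$ of the positive orthant. On the first
simplex, each $u_ix_i$ has mean value $y/(m+2)$. This gives (i) and (ii).

The same comparison gives
$\sum_{x\in\N^{m+1}}(y-\sigma-u\cdot x)^+\le yV(y)/(m+2)$. So the left-hand side in
(iii) is at least $(m+1)y/(m+2)-\sigma$. It remains to write
$y=H(M/(cV(H)))^{1/(m+1)}$ and to use $\mathrm e^x\ge1+x$.
\end{proof}

\section{Construction of a non-zero determinant}\label{sec:det}

We fix $\xi,b,N,\lambda,\rho$ as in Theorem~\ref{thm:mean}.

\subsection*{Auxiliary triples}
A triple is \emph{admissible at level $n$} if it is a non-zero solution in
$\Gamma(n)$ of \eqref{eq:system} with $\kappa=-1/n$. Such a triple has $PQ\ne0$.
Indeed, $|Q-\pi P|<1$, so $P$ and $Q$ can only vanish together. In that case $R$
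would be divisible by $b^{\lceil n\rceil}$ if $\xi=1/\pi$, and by
$b^{\lceil\rho n\rceil}$ if $\xi=\pi$. Its size would then force $R=0$.

We call $n$ a \emph{transition} if there are triples $(P,Q,R)$ and $(P',Q',R')$,
admissible at the levels $n$ and $n+1$, such that
\begin{equation}\label{eq:transition}
PQ'-P'Q\ne0,\qquad RQ'-R'Q\ne0 .
\end{equation}
Transitions play the role of the crossings of the first two minima in the
parametric geometry of numbers \cite{ScSu09}.

\begin{lemma}\label{lem:transition}
For large $x$, the interval $[x,100x/\lambda]$ contains a transition.
\end{lemma}

\begin{proof}
Choose admissible triples at the levels $x,x+1,x+2,\ldots$ in this interval. The
first has $|P|\le b^{2x}$ and the last has $|\pi-Q/P|\le b^{-99x}$. Mahler
\cite{Ma53} proved that $|\pi-a/q|>q^{-42}$ for all integers $a$ and $q\ge2$. So the
ratios $Q/P$ are not all equal, and two consecutive triples, at levels $n$ and
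$n+1$, satisfy $PQ'\ne P'Q$.

Suppose that $RQ'=R'Q$. Then
$$
\pi|RP'-R'P|=|R'(Q-\pi P)-R(Q'-\pi P')|\le2b^{(e_2+e_0)n+4}<b^{\rho n}.
$$
In both cases $b^{\lceil\rho n\rceil}$ divides $RP'-R'P$, which is therefore zero.
Since $PQ'\ne P'Q$, we get $R=R'=0$. Consequently $PQ'-P'Q$ is divisible by
$b^{\lceil n\rceil}$ if $\xi=1/\pi$, and by $b^{\lceil n\rceil+\lceil\rho n\rceil}$ if
$\xi=\pi$. But its absolute value is at most $2b^{(e_1+e_0)n+4}$, where $e_1+e_0$
equals $1-\lambda$ and $1+\lambda$ respectively. This is a contradiction.
\end{proof}

\subsection*{Choice of the parameters}
Put
$$
\Omega=\lceil\log N\rceil,\qquad\delta=\Omega^{-3},\qquad\theta=1-\delta,\qquad
\eps=\Omega^{-6}.
$$
Let $k_0,k_1,k_2$ be the least integers such that
$$
\theta^{-k_0}\ge\mathrm e^\Omega,\qquad\theta^{-k_1}\ge\Omega^{14}\mathrm e^\Omega,\qquad
\theta^{-k_2}\ge\Omega^{16}\mathrm e^\Omega .
$$
Set $K_a=\lfloor\theta^{-k_a}\rfloor$ for $a=0,1,2$, and $k=k_1$, $m=k_0+k_1+k_2$.
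Then $m\ll\Omega^4$, so that $m\eps\ll\Omega^{-2}$. We also have
\begin{equation}\label{eq:K}
\begin{gathered}
K_0K_2\theta^{m-k}<1,\qquad K_0K_1K_2\theta^m=1+O(\eps),\\
m\delta=\log(K_0K_1K_2)+O(\Omega^{-2}).
\end{gathered}
\end{equation}
Finally, put $v_0=1/(\eps\log b)$, $w_0=K_0v_0$ and $J=m/\eps$.

We shall use $m$ weights $\bn=(n_1,\ldots,n_m)$ and $m$ triples $(P_i,Q_i,R_i)$. The
first $k$ are those we want to study. Let $n_1$ be any real number in
$[\Omega^8,\Omega^8/\theta]$. For $i\le k$, put $n_i=n_1\theta^{1-i}$ and
$\kappa_i=\kappa(n_i)$, and let $(P_i,Q_i,R_i)$ be a non-zero solution in $\Gamma(n_i)$
of \eqref{eq:system} with $n=n_i$ and $\kappa=\kappa_i$. It is admissible, so
$P_iQ_i\ne0$ and $|\kappa_i|\le2$.

The other $m-k$ are auxiliary. We claim that there are rational numbers
$\omega_{k+1},\ldots,\omega_m$, exceeding the thresholds of Theorem~\ref{thm:OAI} for
$d=m-k$ and $K=K_0K_2$, and an unbounded set of positive real numbers $S$, such
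that each interval $[S\omega_i,(1+\eps)S\omega_i]$ contains a transition. Indeed,
suppose that the weights preceding $\omega_i$ have been chosen, and let
$\omega>0$ exceed the next threshold. By Lemma~\ref{lem:transition}, for large $S$
there is a transition $n(S)$ with $2\omega\le n(S)/S\le200\omega/\lambda$. Along a
subsequence of the $S$ retained so far, $n(S)/S$ tends to a limit $c$. We take
$\omega_i$ rational in $(c/(1+\eps),c)$ and keep a tail of this subsequence.

Let $\mathcal D$ be given by Lemma~\ref{lem:uniform} for these weights, our $J$,
and some $D_0\ge4\sum\omega_i$. From now on, $S$ is taken in our unbounded set and is
sufficiently large in terms of everything chosen so far.

For $i>k$ put $n_i=S\omega_i$. Let $\mathbf v_i,\mathbf v_i'$ be the two triples
attached to a transition in $[n_i,(1+\eps)n_i]$. Both lie in $\Gamma(n_i)$. We set
\begin{equation}\label{eq:pencil}
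(P_i,Q_i,R_i)=\mathbf v_i+x_i\mathbf v_i',\qquad k<i\le m,
\end{equation}
where the $x_i$ will be chosen later. By \eqref{eq:transition}, there is a rational
value $x_i^*$ of $x_i$ for which this triple is $(P_i^*,0,R_i^*)$, with
$P_i^*R_i^*\ne0$. The $K_0K_2$ points
\begin{equation}\label{eq:points}
(aP_i^*-2\ii lR_i^*)_{k<i\le m},\qquad0\le a<K_0,\quad0\le l<K_2,
\end{equation}
have pairwise distinct $i$-th coordinates for each $i$. Let $D$ in $\mathcal D$
correspond to them, and put $H=SJD$.

As $S$ tends to infinity, so does $H$, while $H/n_i$ stays between positive
constants for $i>k$. Moreover,
$$
w_0+(n_1+\cdots+n_m)/\theta\le H/J=\eps H/m,
$$
so Lemma~\ref{lem:count}~(ii) applies to all the systems of weights used below.

\subsection*{The matrix}
Give $Y,X_1,\ldots,X_m$ the weights $w_0,n_1,\ldots,n_m$, and give $z,U_1,\ldots,U_m$ the
weights $v_0,n_1/\theta,\ldots,n_m/\theta$. Put
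$$
c_i(j,l)=2\ii(jQ_i-lR_i),\qquad0\le j<K_1,\quad0\le l<K_2 .
$$
Let $\varphi$ send a polynomial $F(Y,X)$ to the family, indexed by $(j,l)$, of the jets
of order $H$ of
$$
F\bigl(\mathrm e^z,\,(c_i(j,l)+P_iz+U_i)_{1\le i\le m}\bigr).
$$
Let $\mathbf A$ be the matrix of $\varphi$ on the polynomials of degree at most $H$. Its
columns are indexed by the $(h,\alpha)$ with $w_0h+\bn\cdot\alpha\le H$. Its rows are
indexed by the $(j,l,\tau,\beta)$ with $v_0\tau+\bn\cdot\beta/\theta<H$. By
Lemma~\ref{lem:count} and \eqref{eq:K}, there are $(1+O(\eps))Z$ of each, where
$$
Z=\frac{H^{m+1}}{(m+1)!\,w_0n_1\cdots n_m}.
$$

\begin{proposition}\label{prop:rank}
If $x_i=x_i^*$ for all $i>k$, then $\mathbf A$ has rank $(1+O(\eps))Z$.
\end{proposition}

\begin{proof}
Let $\cA$ be the product of $K_2$ copies of $\C[[z,U_{k+1},\ldots,U_m]]$, indexed by $l$.
Let $\cA_y$ be the ideal of elements with zero jet of order $y$, and put
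$A(y)=\dim\cA/\cA_y$. Thus $A(y)=0$ for $y\le0$. Since $Q_i=0$ for $i>k$, the
substitution defining $\varphi$ does not involve $j$ when applied to
$\C[Y,X_{k+1},\ldots,X_m]$. It therefore maps this ring to $\cA$. Let
$\mathcal B_y\subset\cA$ be the image of the polynomials of degree at most $y$.

\smallskip
\emph{Step 1.} Let $d$ be the dimension of the space of polynomials in
$X_{k+1},\ldots,X_m$ of degree at most $H$. It is bounded independently of $S$. We show
that
\begin{equation}\label{eq:step1}
\dim(\mathcal B_y+\cA_y)/\cA_y\ge A(y-2H/J)-d^2,\qquad y\le H .
\end{equation}
We may assume that $y>0$. Let $E_h$ be the space of polynomials in
$X_{k+1},\ldots,X_m$ of degree at most $y-w_0h$, and let
$\partial=\sum_{i>k}P_i^*\,\partial/\partial X_i$. Let $G_\tau$ consist of the elements of
$E_0$ whose jets of order $y-v_0\tau$ vanish at the $K_2$ points \eqref{eq:points} with
$a=0$. The kernel of the map $\bigoplus_hY^hE_h\to\cA/\cA_y$ is exactly the space
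considered in Lemma~\ref{lem:shid}. Let $W$ be the subspace given by that lemma.

Let $y_h$ be the largest multiple of $H/J=SD$ not exceeding $y-w_0h-w_0$. Let $s_h$ be
the number of monomials in $U_{k+1},\ldots,U_m$ of weight less than $y_h$. Let $r_h$ be
the rank of the map sending $W\cap E_h$ to its jets of order $y_h$ at the points with
$a=0$. For $K_0h\le\tau<K_0(h+1)$ we have $y-v_0\tau\ge y_h$, and so
$$
\dim W/(W\cap G_\tau)\ge r_h .
$$
The space $W\cap E_h$ is $\partial$-stable, hence invariant under translation by
$(P_i^*)_{i>k}$. Its jets of order $y_h$ at all the points \eqref{eq:points} therefore
span a space of dimension at most $K_0r_h$. On the other hand, by the choice of $D$,
the space $E_h$ takes arbitrary jets of order $y_h$ at these points. Thus
$$
\dim(W\cap E_h)-K_0r_h\le\dim E_h-K_0K_2s_h .
$$
Summing over $h$, we deduce from Lemma~\ref{lem:shid} that the left-hand side of
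\eqref{eq:step1} is at least $K_0K_2\sum_hs_h-d^2$. Finally, $y_h\ge y-2H/J-v_0\tau$
whenever $\tau\ge K_0h$. Hence $K_0K_2\sum_hs_h\ge A(y-2H/J)$, which proves
\eqref{eq:step1}.

\smallskip
\emph{Step 2.} The target $\cJ$ of $\varphi$ is the quotient of
$\cA\otimes\prod_{j<K_1}\C[U_1,\ldots,U_k]$ by the terms of weight at least $H$. In this
step $\alpha$ runs over $\N^k$. Let $\Phi_e$ be the $\cA$-submodule of $\cJ$ generated by
the $\varphi(X^\alpha)$ with $\bn\cdot\alpha\le e$.

For $i\le k$, the element $\varphi(X_i)$ differs from $(2\ii jQ_i+U_i)_j$ by an element of
$\cA$. So $\Phi_e$ is also generated by the expansions, at the points
$(2\ii jQ_i)_{i\le k}$, of the polynomials in $X_1,\ldots,X_k$ of degree at most $e$. The
weights $n_1,\ldots,n_k,n_k/\theta$ satisfy the hypothesis of Lemma~\ref{lem:chain} with
$K=K_1$. Since $\cA_y$ annihilates the terms of weight at least $H-y$, that lemma gives
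$$
\cA_y\,\cJ\subset\Phi_{H-y+K_1n_1}\qquad\text{for every real }y .
$$
Put $c=K_1n_1+1$. It follows that $\cJ=\Phi_{H+c}$, and that
$\cA_{H-e+c}\,\varphi(X^\alpha)\subset\Phi_{e-1}$ when $\bn\cdot\alpha=e$.

Let $\mathcal C_y$ be a complement of $\mathcal B_y+\cA_{y+c}$ in $\cA$. The image of
$\mathbf A$ contains $\mathcal B_{H-\bn\cdot\alpha}\,\varphi(X^\alpha)$ for every $\alpha$. By
induction on $\bn\cdot\alpha$, the space $\cJ$ is the sum of this image and of the spaces
$\mathcal C_{H-\bn\cdot\alpha}\,\varphi(X^\alpha)$ with $\bn\cdot\alpha\le H+c$. By
\eqref{eq:step1}, the image has codimension at most
$$
\sum_{\bn\cdot\alpha\le H+c}
\bigl(A(H+c-\bn\cdot\alpha)-A(H-2H/J-\bn\cdot\alpha)+d^2\bigr).
$$
For $y=H+O(H/J)$, Lemma~\ref{lem:count}~(i) gives
$$
\sum_\alpha A(y-\bn\cdot\alpha)=(1+O(\eps))K_0K_2\theta^{m-k}Z .
$$
So the first two terms contribute $O(\eps Z)$. As $S$ tends to infinity, the number
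of $\alpha$ has order $H^k$, whereas $Z$ has order $H^{k+1}$. Hence the terms $d^2$
contribute at most $\eps Z$.
\end{proof}

To control denominators, we change the local coordinates as in \cite{OAI}. Put
$d_i=\lfloor n_i/(\theta v_0)\rfloor$, and let $L_i(T)$ be the Taylor polynomial of
$\log(1+T)$ of degree $d_i$. Let $\mathbf B$ be the matrix with the same index sets as
$\mathbf A$, whose entries are the coefficients of $T^\tau u^\beta$ in
\begin{equation}\label{eq:entry}
(1+T)^h\prod_{i=1}^m\bigl(c_i(j,l)+P_iL_i(T)+u_i\bigr)^{\alpha_i}.
\end{equation}
Give $T$ and $u_i$ the weights of $z$ and $U_i$. The substitution
\begin{equation}\label{eq:change}
z=\log(1+T),\qquad U_i=u_i+P_i\bigl(L_i(T)-\log(1+T)\bigr)
\end{equation}
induces an isomorphism on jets, because $v_0(d_i+1)>n_i/\theta$. It transforms
$\mathbf A$ into $\mathbf B$.

By Proposition~\ref{prop:rank}, the matrix $\mathbf B$ has a minor $\Delta$ of size
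$M=(1+O(\eps))Z$ which is a non-zero polynomial in $x_{k+1},\ldots,x_m$. Its partial
degrees are at most $MH$. We fix \emph{integers} $x_i$ in $[0,MH]$ for which
$\Delta\ne0$. For $i>k$, the ratio $\log(MH)/n_i$ tends to $0$ as $S$ tends to infinity.
So the triple \eqref{eq:pencil} lies in $\Gamma(n_i)$ and satisfies \eqref{eq:system}
with $n=n_i$ and $\kappa=\kappa_i:=-3\eps$.

\section{Proof of Theorem~\ref{thm:mean}}\label{sec:estimates}

We estimate the quantity
$$
\Theta=\frac{m+2}{MH}\,\log_b|\Delta|
$$
from below and from above. Each time we write $\mathbf B$ as a product of matrices. By
the Cauchy--Binet formula, $\Delta$ is then a signed sum over families of $M$ paths
which join its columns to its rows, and which pass through pairwise distinct
indices at every stage. The \emph{value} of a path is the product of the entries
along it. A family contributes the product of the values of its paths.

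Given a family and a function $f$ on its paths, we write
$\av f=\frac{m+2}{MH}\sum f$. The columns and rows of $\Delta$ make up all but a proportion
$O(\eps)$ of the columns and rows of $\mathbf B$. So Lemma~\ref{lem:count}~(ii) gives,
for $c_i=O(1)$,
\begin{equation}\label{eq:means}
\av{w_0h}\approx\av{v_0\tau}\approx1,\qquad
\Bigl\langle\sum_ic_in_i\alpha_i\Bigr\rangle\approx\sum_ic_i,\qquad
\Bigl\langle\sum_ic_in_i\beta_i\Bigr\rangle\approx\theta\sum_ic_i .
\end{equation}
Here and below, $\approx$, $\lesssim$ and $\gtrsim$ denote relations valid up to an
additive error $O(\Omega^{-2})$. Note that $\log(K_1+K_2)\approx\log K_2$ and
$\delta\log K_a\approx0$.

\begin{lemma}\label{lem:lower}
We have $\Theta\gtrsim\log K_1+\rho\log K_2$ if $\xi=1/\pi$, and
$\Theta\gtrsim\log K_0+\rho\log K_1$ if $\xi=\pi$.
\end{lemma}

\begin{proof}
Multiply the column $(h,\alpha)$ by $\prod_i\operatorname{lcm}(1,\ldots,d_i)^{\alpha_i}$.
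This integer is at most $3^{H/(\theta v_0)}=b^{O(\eps H)}$, so $\Theta$ changes by
$O(\Omega^{-2})$. The values of all the paths considered below then lie in $\Z[\ii]$.

Suppose first that $\xi=1/\pi$. With $g=j+l$, we have
$c_i(j,l)=-2\ii gR_i+2\ii j(Q_i+R_i)$. We compute \eqref{eq:entry} in three stages,
$$
(h,\alpha)\to(\tau,\gamma)\to(g,\tau,\gamma')\to(j,l,\tau,\beta).
$$
The first takes the coefficient of $T^\tau u^\gamma$ in
$(1+T)^h\prod(P_iL_i(T)+u_i)^{\alpha_i}$. The second translates $u_i$ by $-2\ii gR_i$, and
the third translates it by $2\ii j(Q_i+R_i)$. By the definition of $\Gamma(n_i)$, the
value of a path is divisible by a power of $b$ with exponent at least
\begin{equation}\label{eq:val}
\rho\,\bn\cdot(\gamma-\gamma')+\bn\cdot(\gamma'-\beta)
=\rho\,\bn\cdot(\gamma-\beta)+(1-\rho)\,\bn\cdot(\gamma'-\beta).
\end{equation}
In a family, the $(\tau,\gamma)$ are distinct and each $(\tau,\gamma')$ occurs at most
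$K_1+K_2$ times. Apply Lemma~\ref{lem:count}~(iii) with the weights $(v_0,\bn/\theta)$,
for which $M/V(H)=(1+O(\eps))K_1K_2$. We have
$\av{v_0\tau+\bn\cdot\beta/\theta}\approx m+1$ by \eqref{eq:means}, and therefore
$$
\av{\bn\cdot(\gamma-\beta)}\gtrsim\log(K_1K_2),\qquad
\av{\bn\cdot(\gamma'-\beta)}\gtrsim\log K_1 .
$$

Suppose now that $\xi=\pi$. We write $c_i(j,l)=2\ii gQ_i-2\ii l(Q_i+R_i)$ and use the
stages
$$
(h,\alpha)\to(g,h,\gamma)\to(j,l,h,\gamma')\to(j,l,\tau,\beta).
$$
The first translates by $2\ii gQ_i$ and the second by $-2\ii l(Q_i+R_i)$. The third takes
the coefficient of $T^\tau u^\beta$ in $(1+T)^h\prod(P_iL_i(T)+u_i)^{\gamma_i'}$. The
exponent of $b$ is again at least \eqref{eq:val}. Apply Lemma~\ref{lem:count}~(iii)
with the weights $(w_0,\bn)$, for which $V(H)=Z$. It gives
$\av{\bn\cdot\gamma}\gtrsim m-\log K_2$ and $\av{\bn\cdot\gamma'}\gtrsim m-\log(K_1K_2)$. Since
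$\av{\bn\cdot\beta}\approx m-\log(K_0K_1K_2)$ by \eqref{eq:K} and \eqref{eq:means}, we get
$$
\av{\bn\cdot(\gamma-\beta)}\gtrsim\log(K_0K_1),\qquad
\av{\bn\cdot(\gamma'-\beta)}\gtrsim\log K_0 .
$$

In both cases, summing \eqref{eq:val} over a family, we find a common power of $b$
which divides the contribution of every family. A non-zero Gaussian integer has
modulus at least $1$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:upper}
We have
$$
\Theta\lesssim e_0\log K_0+e_1\log K_1+e_2\log K_2-\delta\sum_{i\le k}\kappa_i .
$$
\end{lemma}

\begin{proof}
Put $\zeta=2\pi\ii j+z$ and $\eta_i=Q_i-\pi P_i$. Then
\begin{equation}\label{eq:period}
\mathrm e^z=\mathrm e^\zeta,\qquad c_i(j,l)+P_iz=P_i\zeta-2\ii lR_i+2\ii j\eta_i .
\end{equation}
The functions $\zeta^a\mathrm e^{h\zeta}$ are thus evaluated on a segment of length $2\pi K_1$.
We expand them using about $K_1$ frequencies for each value of $h$, in the spirit of
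the dimension count of Landau and Pollak \cite{LaPo62}.

\smallskip
\emph{Step 1: Fourier expansion.} Put $K'=\lceil(1+\Omega^{-2})K_1\rceil$ and
$q=\lceil10H\log b\rceil$. There is a function $\chi$ of class $C^q$, equal to $1$ on
$[-1,2\pi K_1-1]$ and supported inside an open interval of length $2\pi K'$, such that
$$
|\chi^{(a)}|\le\bigl(O(q)/(K'-K_1)\bigr)^a,\qquad0\le a\le q .
$$
One obtains it by convolving the indicator function of an interval $q+1$ times with
the uniform probability density on an interval of length $(K'-K_1)/(q+1)$.

For $0\le a\le q$, expand $(\ii y)^a\chi(y)$ on the interval of length $2\pi K'$ as
$\sum_{\nu\in\Z}f_a(\nu)\mathrm e^{\ii\nu y/K'}$. Leibniz' rule and $q$ integrations by parts
give
\begin{equation}\label{eq:fourier}
|f_a(\nu)|\le(7K')^a\min\bigl\{1,(B/(\mathrm e|\nu|))^q\bigr\}
\end{equation}
for some positive integer $B\ll q\Omega^2$ independent of $a$. Since
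$K_0/K_1\ll\Omega^{-14}$, we have
\begin{equation}\label{eq:band}
w_0B/K'\ll\eps H .
\end{equation}
For $0\le j<K_1$ and $\tau'<H/v_0\le q-2$, we may differentiate term by term. The
Taylor coefficient of order $\tau'$ of $\zeta^a\mathrm e^{h\zeta}$ at $2\pi\ii j$ is therefore
$$
\sum_{\nu\in\Z}f_a(\nu-K'h)\,\mathrm e^{2\pi\ii j\nu/K'}\,\frac{(\nu/K')^{\tau'}}{\tau'!}.
$$

\smallskip
\emph{Step 2: the value of a path.} By \eqref{eq:period}, the matrix $\mathbf B$ factors
through the stages
$$
(h,\alpha)\to(\nu,\gamma)\to(l,\nu,\gamma')\to(j,l,\tau',\beta')\to(j,l,\tau,\beta),
$$
where $\alpha\ge\gamma\ge\gamma'\ge\beta'\ge\beta$ and $(j,l,\tau',\beta')$ is a row index of
$\mathbf A$. In multi-index notation, the entries of the first three matrices are
\begin{gather*}
\binom\alpha\gamma P^{\alpha-\gamma}f_{|\alpha-\gamma|}(\nu-K'h),\qquad
\binom\gamma{\gamma'}(-2\ii lR)^{\gamma-\gamma'},\\
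\binom{\gamma'}{\beta'}(2\ii j\eta)^{\gamma'-\beta'}\,
\mathrm e^{2\pi\ii j\nu/K'}\,\frac{(\nu/K')^{\tau'}}{\tau'!}.
\end{gather*}
The fourth matrix is that of \eqref{eq:change}. By Cauchy's inequality on $|T|=1/2$,
its entries have modulus at most $2^{\tau+|\beta'|}\,b^{2\bn\cdot(\beta'-\beta)}$.

We have $|\alpha|\le H/\Omega^8$ and $\log K_2\ll\Omega$. So the binomial coefficients and the
powers of $2j$, $2l$ and $7K'$ are at most $b^{O(\eps H)}$. The same bound holds for
$2^\tau$ and for $\mathrm e^{h+B/K'}$.

Write $|\nu-K'h|=xB$, and call the path \emph{far} if $x>1$. We have
$$
\frac{|\nu/K'|^{\tau'}}{\tau'!}\le\max\{1,x\}^{\tau'}\,\mathrm e^{h+B/K'}.
$$
For a far path, \eqref{eq:fourier} supplies a factor
$(\mathrm ex)^{-q}\le b^{-10H}x^{-\tau'-2}$. Let $\psi$ equal $H$ on the far paths and $0$ on
the others. By \eqref{eq:system}, the value of a path has modulus at most
$\max\{1,x\}^{-2}\,b^{\Psi+O(\eps H)}$, where
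\begin{align*}
\Psi={}&(e_1-e_2)\,\bn\cdot(\alpha-\gamma)+(e_2-e_0)\,\bn\cdot(\alpha-\gamma')\\
&+\sum_{i=1}^m(e_0-\kappa_i)n_i(\alpha_i-\beta_i')+2\,\bn\cdot(\beta'-\beta)-10\psi .
\end{align*}
The sum of $\max\{1,x\}^{-2}$ over the paths leaving a given column is bounded by a
power of $H$ whose exponent does not depend on $S$. So it is at most $b^{\eps H}$. The
expansion of $\Delta$ therefore converges absolutely, and $\Theta\lesssim\sup\av\Psi$,
the supremum being taken over all families.

\smallskip
\emph{Step 3: counting.} In a family, the $(j,l,\tau',\beta')$ are $M$ distinct row
indices. So \eqref{eq:means} also holds with $\beta'$ in place of $\beta$. Hence
$\av{\bn\cdot(\beta'-\beta)}\approx0$ and, by \eqref{eq:K},
$$
\Bigl\langle\sum_{i=1}^m(e_0-\kappa_i)n_i(\alpha_i-\beta_i')\Bigr\rangle
\approx\delta\sum_{i=1}^m(e_0-\kappa_i)
\approx e_0\log(K_0K_1K_2)-\delta\sum_{i\le k}\kappa_i .
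$$

The paths which are not far give distinct points $(\nu+B,\gamma)$ of $\N^{m+1}$. To the
far paths we assign further distinct points arbitrarily. Apply
Lemma~\ref{lem:count}~(iii) with $c=1$ and the weights $(w_0/K',\bn)$. Here $V(H)=K'Z$,
so $y\le H$. By \eqref{eq:band}, each path contributes at most
$w_0h+\bn\cdot\gamma+\psi+O(\eps H)$ to the sum in that lemma. Since
$\log K'\approx\log K_1$, we deduce from \eqref{eq:means} that
$$
\av{\bn\cdot(\alpha-\gamma)}\lesssim\log K_1+\av\psi .
$$
The same argument for the points $(\nu+B,\gamma')$, with $c=K_2$, gives
$$
\av{\bn\cdot(\alpha-\gamma')}\lesssim\log(K_1K_2)+\av\psi .
$$
The numbers $e_1-e_2$ and $e_2-e_0$ are positive, with sum $1+3\lambda<10$. So the total
coefficient of $\av\psi$ is negative, and
$$
\av\Psi\lesssim(e_1-e_2)\log K_1+(e_2-e_0)\log(K_1K_2)+e_0\log(K_0K_1K_2)
-\delta\sum_{i\le k}\kappa_i .
$$
This is the required bound.
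\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:mean}]
We compare Lemmas~\ref{lem:lower} and~\ref{lem:upper}, recalling that
$\log K_a=\Omega+O(\log\Omega)$. For $\xi=1/\pi$, all the terms which do not involve
$\lambda$ cancel, and
$$
\delta\sum_{i\le k}\kappa_i\lesssim\lambda\log\frac{K_1K_2}{K_0^2}\ll\lambda\log\Omega .
$$
For $\xi=\pi$, we get
$$
\delta\sum_{i\le k}\kappa_i\lesssim
(1+2\lambda-\rho)\log\frac{K_1}{K_0}+(\rho-\lambda)\log\frac{K_2}{K_0}\ll\log\Omega .
$$
The errors $O(\Omega^{-2})$ are absorbed, because $\lambda\ge1/\Omega$. Since
$\kappa_i\ge-1/n_i$ and $\delta\sum_{i\le k}1/n_i\le\Omega^{-8}$, the same bounds hold with
$\kappa_i^+$ in place of $\kappa_i$.

These bounds are uniform in $n_1$. Integrating them against $dn_1/n_1$ over
$[\Omega^8,\Omega^8/\theta]$, we obtain the required estimate for the integral of
$\kappa(n)^+\,dn/n$ over $[\Omega^8,\Omega^8\theta^{-k}]$. This interval contains
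$[(\log N)^9,N]$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Our bounds are averages over the length $n$, and they give no information at a
prescribed length. They also remain very far from the expected value $b^n$. A word
of complexity $wn$ is only guaranteed to produce a repetition of a given shape $\rho$
on a proportion of about $1/w$ of the logarithmic scales. There are about $\log N$
such scales below $N$. So the argument of Section~\ref{sec:deduce} cannot reach
$n^{1+\eps}$.

The difference between $\pi$ and $1/\pi$ is visible in Lemma~\ref{lem:lower}. For
$1/\pi$, the largest power of $b$ divides differences between interpolation points.
It then cancels exactly the main term $\log K_1$ of the analytic estimate. For $\pi$,
it divides the slopes $P_i$, and a term of the size of $\log(K_1/K_0)$ is lost. We do
not know whether Theorem~\ref{thm:inv} holds for $\pi$.

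Finally, we have used that all the interpolation points lie above $Y=1$, and that
$\mathrm e^{h\zeta}$ is bounded on the line joining the periods. Neither property holds
for a real logarithm such as $\log(1+1/a)$, which we have not treated.

\end{document}
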